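\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{D}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\bB}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\dist}{\mathsf d}
\newcommand{\meas}{\mathfrak m}
\newcommand{\kato}{\mathrm k}
\newcommand{\un}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dGH}{\dist_{\mathrm{GH}}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\RCD}{RCD}
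\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diam}{diam}

\title[Kato limits without a Dini condition]{Regularity of non-collapsed Kato limits without a Dini condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider non-collapsed limits of complete Riemannian $n$-manifolds with a uniform Kato bound on the Ricci curvature, with no assumption on the rate at which the Kato constant tends to zero. For every $\alpha\in(0,1)$, we show that such a limit is a $\cC^\alpha$ manifold outside a closed set of singular points which is $(n-2)$-rectifiable and has locally finite $(n-2)$-dimensional measure. We also prove volume continuity and the rectifiability of all the singular strata.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the regularity of non-collapsed Kato limit spaces. These spaces were introduced by Carron, Mondello and Tewodrose in \cite{CMT1} and studied further in \cite{CMT2,CMT3}.

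Let $(M^n,g)$ be a complete connected Riemannian manifold without boundary, with $n\ge2$. Write $\nu_g$ for its volume measure, $H$ for its heat kernel and $\Ric_-$ for the negative part of the least eigenvalue of its Ricci tensor. Its Kato constant at time $t>0$ is
\[
\kato_t(M,g):=\sup_{x\in M}\int_0^t\int_M H(s,x,y)\Ric_-(y)\di\nu_g(y)\di s .
\]
Fix $T,v>0$ and a non-decreasing function $f:(0,T]\to\R_+$ with $\lim_{t\to0}f(t)=0$ and $f(T)\le 1/(16n)$. A \emph{non-collapsed Kato limit space} is a pointed Gromov--Hausdorff limit $(X,\dist,o)$ of manifolds $(M_i^n,g_i,o_i)$ such that
\begin{gather}
\kato_t(M_i,g_i)\le f(t)\quad\text{for all }t\in(0,T],\tag{K}\label{K}\\
\nu_{g_i}(B_{\sqrt T}(o_i))\ge vT^{n/2}.\tag{NC}\label{NC}
\end{gather}
The regular set $\cR\subset X$ consists of the points at which $\R^n$ is a tangent cone. For $\alpha\in(0,1)$, let $\cU_\alpha$ be the largest open $\cC^\alpha$ manifold in $X$. By this we mean the set of points having a neighbourhood which is mapped onto an open subset of $\R^n$ by an $\alpha$-H\"older homeomorphism with $\alpha$-H\"older inverse.

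The inclusion $\cR\subset\cU_\alpha$ is proved in \cite[Theorem 1.2]{CMT2} for limits of closed manifolds, under the strong Kato condition $\int_0^T\sqrt{f(t)}\,t^{-1}\di t<\infty$. In \cite{CMT3} it is extended to complete manifolds, and the condition is relaxed to
\begin{equation}\label{Dini}\tag{Dini}
\int_0^T\frac{f(t)}t\di t<\infty .
\end{equation}
To our knowledge, \eqref{Dini} is the weakest assumption under which this inclusion, volume continuity, or the conical structure of tangent cones has been obtained. As for the size of $X\setminus\cU_\alpha$, the known result is that it has Hausdorff dimension at most $n-2$ in the strong Kato setting \cite[Appendix A]{CMT2}.

Our first theorem removes \eqref{Dini}, and it replaces the dimension bound by rectifiability and a bound on the measure. A set is called $k$-rectifiable if, up to an $\cH^k$-null set, it is covered by countably many bi-Lipschitz images of compact subsets of $\R^k$. We write $B_r(A)$ for the $r$-neighbourhood of $A$.

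\begin{theorem}\label{th:main}
Let $(X,\dist,o)$ be a non-collapsed Kato limit space and $\alpha\in(0,1)$. Then $\cR\subset\cU_\alpha$, and the closed set $X\setminus\cU_\alpha$ is $(n-2)$-rectifiable with locally finite $\cH^{n-2}$ measure. Moreover, there is $C=C(n,f,v,\alpha)$ such that $\Sigma:=B_{\sqrt T}(o)\setminus\cU_\alpha$ satisfies
\[
\cH^{n-2}(\Sigma)\le CT^{\frac n2-1}\qquad\text{and}\qquad \cH^n(B_r(\Sigma))\le CT^{\frac n2-1}r^2\quad\text{for all }r\in(0,\sqrt T].
\]
\end{theorem}

For non-collapsed Ricci limits, the first assertion is due to Cheeger and Colding \cite{CC} and the others to Cheeger, Jiang and Naber \cite{CJN}.

Theorem \ref{th:main} comes with a description of all the singular strata. Let $\cS^k$ be the set of points of $X$ at which no tangent cone splits off $\R^{k+1}$. Following \cite{CN,CJN}, a ball $B_s(x)$ is \emph{$(k,\eta)$-symmetric} if its pointed Gromov--Hausdorff distance to the ball of radius $s$ about the vertex of some metric cone $\R^k\times C(Z)$ is less than $\eta s$. Let $\cS^k_{\eta,r}$ be the set of $x\in X$ such that $B_s(x)$ is $(k+1,\eta)$-symmetric for no $s\in[r,\sqrt T]$.

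\begin{theorem}\label{th:strata}
Let $(X,\dist,o)$ be the limit of manifolds $(M_i^n,g_i,o_i)$ satisfying \eqref{K} and \eqref{NC}.
\begin{enumerate}[\rm(i)]
\item The measures $\nu_{g_i}$ converge to $\cH^n$.
\item Every tangent cone of $X$ is a metric cone, all tangent cones at points of $\cR$ are Euclidean, and $X\setminus\cR=\cS^{n-2}$.
\item For $0\le k\le n$ the set $\cS^k$ is $k$-rectifiable. For all $\eta>0$ and $r\in(0,\sqrt T]$,
\[
\cH^n\big(B_r(\cS^k_{\eta,r}\cap B_{\sqrt T}(o))\big)\le C(n,f,v,\eta)\,T^{k/2}r^{n-k}.
\]
\end{enumerate}
\end{theorem}

Under the strong Kato condition, (i) and (ii) are results of \cite{CMT1,CMT2}. For $k\le n-2$, statement (iii) appears to be new even under that condition. The exponent $n-k$ cannot be improved, as products of $\R^k$ with a cone show.

The starting point is a Bishop--Gromov inequality whose error term does not accumulate over the scales.

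\begin{theorem}\label{th:BG}
Let $(M^n,g)$ be complete with $\kato_T(M,g)\le\gamma<1/(n-2)$, where $1/0=\infty$. Then for all $x\in M$ and $0<r\le R\le\sqrt T$,
\[
\frac{\nu_g(B_R(x))}{R^n}\le \exp\big(C(n,\gamma)\,\kato_{R^2}(M,g)\big)\,\frac{\nu_g(B_r(x))}{r^n}.
\]
\end{theorem}

In the corresponding inequality of \cite{CMT3} the error is $\int_r^R\kato_{s^2}(M,g)s^{-1}\di s$, which is the source of \eqref{Dini}. A volume comparison under a Kato-type bound on a power $\Ric_-^\beta$, with $\beta>2n/(n+2)$, is given in \cite{Wu}.

Let us describe the proofs. The time change of \cite{CMT3} turns $M$ into a weighted manifold satisfying an $\RCD(K,N)$ condition with $N>n$. The theory of non-collapsed $\RCD$ spaces does not apply to it, and Kato limits themselves may branch \cite{CMT4}. We use two further properties of the weight. First, its potential is bounded. A reparametrization of geodesics due to Wylie and Yeroshkin \cite{WY} (see also \cite{Yang}) then yields a volume comparison with exponent exactly $n$, hence Theorem \ref{th:BG}. Second, the potential is almost superharmonic. By the weak Harnack inequality, the errors in the Laplacian comparison theorem then form a telescoping series (Proposition \ref{prop:sum}). This summability holds for every $f$ and takes the place of \eqref{Dini}.

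For the strata we follow the plan of \cite{CJN}: a sharp cone splitting estimate implies that almost splitting maps do not degenerate, so that they are bi-Lipschitz on a large part of the stratum. The induction on the drop of a monotone quantity goes back to Naber and Valtorta \cite{NV}. The results of \cite{CJN} require a pointwise Ricci bound, so we prove each step here, and we do so differently. The sharp estimate is obtained from the volume ratio by an $L^1$ duality argument (Lemma \ref{lem:b}) instead of the local entropy. The neck decomposition is replaced by a stopping time argument for a discrete measure (Section \ref{sec:strata}).

Two related results are not contained in ours. Lee \cite{Lee} used Ricci flow to show that compact three-dimensional non-collapsed strong Kato limits are manifolds everywhere. The recent preprint \cite{OAI} announces bi-Lipschitz charts at regular points of non-collapsed $\RCD(K,n)$ spaces; it does not cover Kato limits, and we make no claim about $\alpha=1$. In the Appendix we show that, for $n\ge4$, Theorem \ref{th:strata}(i) fails if $f$ is only assumed to be small.

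\section{Preliminaries}

Our sign convention is $\Delta=\operatorname{tr}\Hess$. We write $\bB^k_r$ for the Euclidean ball of radius $r$ in $\R^k$ and $\omega_n$ for the volume of $\bB^n_1$. On a metric measure space $(X,\dist,\meas)$ we set
\[
V(x,r):=\frac{\meas(B_r(x))}{\omega_nr^n}.
\]
\emph{Rescaling by $r$} means passing to $(X,r^{-1}\dist,r^{-n}\meas)$.

\subsection{Time change and admissible spaces}

\begin{D}
Let $\kappa>0$. A \emph{$\kappa$-admissible manifold} is a complete manifold $(M^n,g)$ with a measure $\meas=e^{-\psi}\nu_g$, where $\psi$ is smooth and
\begin{equation}\label{eq:adm}
\Ric+\Hess\psi-\kappa^{-1}d\psi\otimes d\psi\ge-\kappa g,\qquad 0\le\psi\le\kappa,\qquad L\psi\le\kappa .
\end{equation}
Here $L:=\Delta-\langle d\psi,d\,\cdot\rangle$. A \emph{$\kappa$-admissible space} is a pointed measured Gromov--Hausdorff limit of $\kappa$-admissible manifolds $(M_i,x_i)$ with $\inf_iV(x_i,1)>0$. A \emph{blow-up space} is such a limit of $\kappa_i$-admissible manifolds, or equivalently spaces, with $\kappa_i\to0$.
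\end{D}

The first inequality in \eqref{eq:adm} is the $\RCD(-\kappa,n+\kappa)$ condition. By stability, blow-up spaces are $\RCD(0,n)$. Admissibility is preserved if we increase $\kappa$ or rescale by $r\le1$. After such a rescaling, the right-hand sides of the first and third inequalities may even be multiplied by $r^2$.

\begin{prop}[\cite{CMT3}]\label{prop:TC}
Let $(M^n,g)$ be complete with $\kato_1(M,g)\le\gamma$, where $0<\gamma<1/(n-2)$. There are $\kappa=\kappa(n,\gamma)$ and a smooth function $h:M\to[0,\kappa]$ such that $(M,e^{2h}g,e^{2h}\nu_g)$ is $\kappa$-admissible. If $\gamma\le1/(16n)$, one can take $\kappa=C(n)\gamma$.
\end{prop}

\begin{proof}
Choose $\lambda>n-2$ and $\beta>0$ with $\lambda\gamma\le1-e^{-\beta}$. If $\gamma\le 1/(16n)$, take $\beta=1$ and $\lambda=1/(2\gamma)$. By \cite[Corollary 3.2 and Remark 3.3]{CMT3}, there is $\varphi\in\cC^2(M)$ with
\[
1\le\varphi\le2e^\beta,\qquad \Delta_g\varphi+\lambda\Ric_-\varphi\le2\beta\varphi .
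\]
Set $h=\lambda^{-1}\log\varphi$. By \cite[Corollary 2.3 and Section 3.2]{CMT3}, $(M,e^{2h}g,e^{2h}\nu_g)$ satisfies the Bakry--\'Emery condition with curvature $-2\beta/\lambda$ and dimension $n+(n-2)^2/(\lambda-n+2)$. Its potential is $\psi=(n-2)h$ and its Laplacian is $L=e^{-2h}\Delta_g$. Since $\Delta_gh\le\Delta_g\varphi/(\lambda\varphi)\le2\beta/\lambda$, we obtain \eqref{eq:adm}. These inequalities only involve the $2$-jet of $h$. So, after doubling $\kappa$, we may replace $h$ by a smooth approximation, in the fine $\cC^2$ topology, of $h$ plus a small positive constant.
\end{proof}

\subsection{Harmonic functions}

Let $M$ be a $\kappa$-admissible manifold with $\kappa\le1$. Integrals on $M$ are taken with respect to $\meas$ unless stated otherwise. The following facts are standard. The constants depend only on $n$ and on an upper bound for the radii.

\begin{enumerate}[({A}1)]
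\item Balls satisfy doubling, Poincar\'e and Sobolev inequalities. For $t\le1$ the kernel of $P_t=e^{tL}$, still denoted by $H$, satisfies
\[
C^{-1}e^{-C\dist^2(x,y)/t}\le\meas(B_{\sqrt t}(x))H(t,x,y)\le Ce^{-\dist^2(x,y)/5t}.
\]
If $w\ge0$ on $B_{2r}$ and $\lambda\ge0$ is a constant, Moser iteration gives
\begin{align}
Lw\le\lambda\ &\Longrightarrow\ \fint_{B_r}w\le C\Big(\inf_{B_r}w+\lambda r^2\Big),\label{eq:WH}\\
Lw\ge-\lambda\ &\Longrightarrow\ \sup_{B_r}w\le C\Big(\fint_{B_{2r}}w+\lambda r^2\Big);\label{eq:MV}
\end{align}
see \cite{SC}. Combined with Bochner's formula, it also gives $\sup_{B_r}|dw|\le C(r^{-1}\fint_{B_{2r}}|w|+\lambda r)$ for any solution of $Lw=\lambda$.
\item There is a cut-off function $\chi$ with values in $[0,1]$, compactly supported in $B_r$ and equal to $1$ on $B_{r/2}$, such that $r|d\chi|+r^2|L\chi|\le C$ \cite[Lemma 3.1]{MN}.
\item Along a converging sequence $(M_i,x_i)\to(Y,x)$, harmonic functions on $B_R(x_i)$ with bounded $H^{1,2}$ norms subconverge to a harmonic function on $B_R(x)$. On smaller concentric balls the convergence is uniform, and the scalar products of the differentials converge in $L^1$. Conversely, a harmonic function on $B_R(x)$ is, on any smaller concentric ball, such a limit \cite{AH17,AH18}.
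\end{enumerate}

For a harmonic function $w$ we set
\[
Q(w):=|\Hess w|^2+(\Ric+\Hess\psi+\kappa g)(\nabla w,\nabla w),\qquad D(w,x,r):=r^2\fint_{B_r(x)}Q(w).
\]
Both terms of $Q$ are non-negative quadratic forms, so $D(\cdot,x,r)^{1/2}$ is a seminorm. By doubling, $D(w,x,r/2)\le CD(w,x,r)$. Bochner's formula reads
\begin{equation}\label{eq:Boch}
\tfrac12L|dw|^2=Q(w)-\kappa|dw|^2 .
\end{equation}
Integrating it against a cut-off function, we get for any constant $c$
\begin{equation}\label{eq:Cacc}
D(w,x,r/2)\le C\fint_{B_r(x)}\Big(\big||dw|^2-c\big|+\kappa r^2|dw|^2\Big).
\end{equation}

\begin{D}
A \emph{$(k,\eps)$-splitting} of a ball $B$ is a harmonic map $u:B\to\R^k$ whose Gram matrix $G_u=(\langle du_a,du_b\rangle)_{a,b}$ satisfies $G_u\le(1+\eps)\Id$ on $B$ and $\fint_B\|G_u-\Id\|\le\eps$. For $k=0$, the constant map is a $(0,\eps)$-splitting.
\end{D}

Applying \eqref{eq:MV} to $(|d\langle\xi,u_i\rangle|^2-1)_+$ for unit vectors $\xi$, we deduce from (A3) and \eqref{eq:Boch}:
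\begin{enumerate}
\item[(A4)] If $\kappa_i\to0$ and $u:B_R(x)\to\R^k$ is a harmonic map on the limit with $G_u=\Id$, then on any smaller concentric ball $u$ is a uniform limit of $(k,\eps_i)$-splittings with $\eps_i\to0$.
\end{enumerate}

\subsection{Results from RCD theory and the Reifenberg theorem}

Let $(Y,\dist,\meas)$ be an $\RCD(0,n)$ space.
\begin{enumerate}[(R1)]
\item If $Y$ contains a line, it splits off $\R$ along this line \cite{Gigli}. A harmonic map $u:Y\to\R^k$ with $G_u=\Id$ is the projection of a splitting $Y=\R^k\times Y'$, and $Y'$ is a point if $k=n$ \cite[Lemma 1.21]{ABS}.
\item If $\meas\ll\cH^n$, then $\meas=c\cH^n$ for some constant $c>0$ \cite{BGHZ}.
\item Assume that $\meas=\cH^n$. If $V(y,\cdot)$ is constant on $[1,\infty)$, then $Y$ is a metric cone with vertex $y$ over a compact $\RCD(n-2,n-1)$ space, and $Y=\R^n$ if the constant is $1$. All tangent cones of $Y$ are metric cones, and at almost every point they are Euclidean. Such a cone which splits off $\R^{n-1}$ is $\R^n$ or a half-space \cite{DPG16,DPG18}.
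\item Assume that $\meas=\cH^n$ and that $Y=\R^k\times C(Z)$ is a cone with vertex $y$, where $C(Z)$ contains no line. Any harmonic function $w$ on $B_1(y)$ can be written $w=\ell+w'$, where $\ell$ is an affine function of the $\R^k$ variable, $w'$ is $L^2$-orthogonal to all such functions on every $B_s(y)$ with $s<1$, and
\[
\fint_{B_s(y)}|dw|^2=|d\ell|^2+\fint_{B_s(y)}|dw'|^2,\qquad\lim_{s\to0}\fint_{B_s(y)}|dw'|^2=0 .
\]
\end{enumerate}
Statement (R4) is separation of variables. One has $w=\sum_j a_j\rho^{\alpha_j}\phi_j$, where $\rho=\dist(y,\cdot)$ and the $\phi_j$ are the eigenfunctions of the cross-section of $Y$, with eigenvalues $\alpha_j(\alpha_j+n-2)$. By the Lichnerowicz and Obata theorems \cite{Ket}, the non-constant terms have $\alpha_j\ge1$, and those with $\alpha_j=1$ are linear functions on $\R^k$.

Finally, we recall the intrinsic Reifenberg theorem \cite[Appendix 1]{CC}.
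\begin{enumerate}
\item[(R5)] For $\alpha\in(0,1)$ there is $\eps(n,\alpha)>0$ with the following property. If, in a complete metric space, $\dGH(B_t(y),\bB^n_t)\le\eps(n,\alpha)t$ for all $y\in B_s(x)$ and $t\le s$, then a neighbourhood of $x$ is $\alpha$-bi-H\"older homeomorphic to an open subset of $\R^n$.
\end{enumerate}

\section{Volume and Laplacian comparison}

In this section $M$ is a $\kappa$-admissible manifold, $x\in M$ and $\rho=\dist(x,\cdot)$. In polar coordinates at $x$ we write $\di\meas=\cJ(t,\xi)\di t\di\xi$, with $\cJ=0$ beyond the cut locus. Before the cut locus, $m:=\partial_t\log\cJ=L\rho$ satisfies $\Delta\rho=m+\psi'$, and the Riccati inequality gives
\begin{equation}\label{eq:Ric}
m'\le-\frac{(m+\psi')^2}{n-1}+\kappa .
\end{equation}

\subsection{Almost monotonicity of the volume ratio}

\begin{prop}\label{prop:BG}
For $0<r\le R$, set $A=\exp(2\kappa+\kappa e^{4\kappa}R^2)$. Then
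\[
\frac{\cJ(R,\xi)}{R^{n-1}}\le A\,\frac{\cJ(r,\xi)}{r^{n-1}},\qquad V(x,R)\le A\,V(x,r),\qquad V(x,R)\le A .
\]
\end{prop}

\begin{proof}
As in \cite{WY}, set $p=e^{2\psi/(n-1)}$ along the geodesic and $s(t)=\int_0^tp^{-1}$. Then $e^{-2\kappa/(n-1)}t\le s(t)\le t$. By \eqref{eq:Ric} we have $(pm)'\le-pm^2/(n-1)+\kappa p$. Hence
\[
(s^2pm)'\le2sm-\frac{s^2pm^2}{n-1}+\kappa ps^2\le\frac{n-1}p+\kappa ps^2\le(n-1+\kappa e^{4\kappa}s^2)s' .
\]
Integrating from $0$ gives $m\le\big(\frac{n-1}s+\frac13\kappa e^{4\kappa}s\big)s'$. If $R$ is less than the cut distance, a second integration gives
\[
\frac{\cJ(R,\xi)}{\cJ(r,\xi)}\le\Big(\frac{s(R)}{s(r)}\Big)^{n-1}\exp(\kappa e^{4\kappa}R^2)\le A\Big(\frac Rr\Big)^{n-1}.
\]
Otherwise the first inequality is trivial. The second follows from the identity $\omega_nV(x,R)=\int\!\int_0^1R^{1-n}\cJ(\tau R,\xi)\di\tau\di\xi$, and the third by letting $r\to0$.
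\end{proof}

\begin{proof}[Proof of Theorem \ref{th:BG}]
By scaling we may assume that $R=1$, and by the classical Bishop--Gromov theorem that $\kato:=\kato_1(M,g)>0$. Apply Proposition \ref{prop:TC}, with the bound $\kato$ if $\kato\le1/(16n)$ and with the bound $\gamma$ otherwise. In both cases $\kappa\le C(n,\gamma)\kato$. Denote by $\tilde B$ the balls of $e^{2h}g$. Then $B_1(x)\subset\tilde B_{e^\kappa}(x)$, $\tilde B_r(x)\subset B_r(x)$ and $\nu_g\le\meas\le e^{2\kappa}\nu_g$. The result follows from Proposition \ref{prop:BG}.
\end{proof}

From now on $\kappa\le1$. The inequalities on $V$ in Proposition \ref{prop:BG} pass to admissible spaces. For $r\in(0,1]$, the quantity
\[
\Theta(x,r):=\sup_{r\le s\le1}V(x,s)
\]
is non-increasing in $r$ and satisfies
\begin{equation}\label{eq:Theta}
V(x,r)\le\Theta(x,r)\le V(x,r)+C\kappa\le C .
\end{equation}

\subsection{Summability of the Laplacian defect}

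Since $\rho^2$ is locally semiconcave, the distribution $\sigma_x:=2n\,\meas-L\rho^2$ is a signed Radon measure with non-negative singular part. We set $\iota(r):=\inf_{B_r(x)}\psi$ and
\[
e(x,r):=r^{-n}|\sigma_x|(B_r(x))+r^{-n}\int_{B_r(x)}(\psi-\iota(r))+\kappa r^2 .
\]
Whenever we rescale by $r$, we replace $\kappa$ by $\kappa r^2$ in the definitions of $e$ and $Q$. In this way $e$ and $D$ are scale invariant, harmonic functions being divided by $r$.

\begin{prop}\label{prop:sum}
Let $R\le1/32$, $r_j=2^{-j}R$ and $J\ge0$. Then
\[
\sum_{j=0}^Je(x,16r_j)\le C(n)\big(\Theta(x,r_J)-\Theta(x,32R)+\kappa\big).
\]
\end{prop}

\begin{proof}
The function $r^ne(x,r)$ is non-decreasing, so $e(x,r)\le C\int_r^{2r}e(x,t)t^{-1}\di t$. In view of \eqref{eq:Theta}, it suffices to prove that for $0<s<t\le1$,
\begin{equation}\label{eq:sum}
\int_s^te(x,r)\frac{\di r}r\le2\omega_n\big(V(x,s)-V(x,t)\big)+C\kappa .
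\end{equation}

\textbf{Step 1.} We bound the negative part $\sigma_x^-$. By \eqref{eq:Ric},
\[
\big(t^2(m+\psi')\big)'\le n-1+t^2\psi''+\kappa t^2.
\]
Integrating by parts as in \cite{WW}, we get
\[
t^2m(t)\le(n-1)t+2\int_0^t(\psi(s)-\psi(t))\di s+\frac{\kappa t^3}3 .
\]
Let $y\in B_r(x)$ lie outside the cut locus, and let $\gamma_y:[0,1]\to M$ be the minimizing geodesic from $x$ to $y$. Since $L\rho^2=2+2\rho m$ and $\psi(y)\ge\iota(r)$,
\[
L\rho^2(y)-2n\le4\int_0^1\big(\psi(\gamma_y(\tau))-\iota(r)\big)\di\tau+\kappa r^2 .
\]
For a function $\phi\ge0$, the first inequality of Proposition \ref{prop:BG} gives
\[
\int_{B_r(x)}\phi(\gamma_y(\tau))\di\meas(y)\le C\tau^{-n}\int_{B_{\tau r}(x)}\phi\le Cr^n\fint_{B_{\tau r}(x)}\phi .
\]
Since $L\psi\le\kappa$, inequality \eqref{eq:WH} applied to $\psi-\iota(2r)$ gives, for $\tau\in(0,1]$,
\[
\fint_{B_{\tau r}(x)}(\psi-\iota(r))\le C\big(\iota(\tau r)-\iota(2r)+\kappa r^2\big).
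\]
As $\iota$ is non-increasing, these three inequalities yield
\begin{equation}\label{eq:neg}
r^{-n}\Big(2\sigma_x^-(B_r(x))+\int_{B_r(x)}(\psi-\iota(r))\Big)\le C\int_0^1\big(\iota(\tau r)-\iota(2r)\big)\di\tau+C\kappa r^2 .
\end{equation}

\textbf{Step 2.} Since $0\le\iota\le\kappa$,
\[
\int_s^t\big(\iota(\tau r)-\iota(2r)\big)\frac{\di r}r=\int_{\tau s}^{2s}\iota(r)\frac{\di r}r-\int_{\tau t}^{2t}\iota(r)\frac{\di r}r\le\kappa\log\frac2\tau .
\]
Thus the right-hand side of \eqref{eq:neg} has integral at most $C\kappa$ with respect to $\di r/r$. On the other hand, testing $\sigma_x$ against radial functions shows that for a.e.\ $r$,
\[
\sigma_x(B_r(x))=2n\,\meas(B_r(x))-2r\,\partial_r\meas(B_r(x))=-2\omega_nr^{n+1}\partial_rV(x,r).
\]
The function $V(x,\cdot)$ is locally Lipschitz and $|\sigma_x|=\sigma_x+2\sigma_x^-$, so \eqref{eq:sum} follows.
\end{proof}

\section{Blow-up spaces and Reifenberg regularity}

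By Proposition \ref{prop:BG}, blow-up spaces satisfy $V\le1$. Their class is stable under change of base point and, by a diagonal argument, under taking tangent cones. The next proof is a version of the degree arguments of \cite{Colding,CC,CMT1,CMT2}.

\begin{prop}\label{prop:vol}
If $(Y,\dist,\meas)$ is a blow-up space, then $\meas=\cH^n$ and $Y$ is not a half-space.
\end{prop}

\begin{proof}
Since $V\le1$ we have $\meas\ll\cH^n$, so $\meas=c\cH^n$ by (R2). By (R3), $(\R^n,c\cH^n)$ is a tangent cone of $Y$, hence a blow-up space, and $c\le1$. We may therefore assume that $Y$ is $\R^n$ or $\{x_1\ge-10\}\subset\R^n$, based at $0$. We must show that $Y=\R^n$ and $c\ge1$.

Let $(M_i,y_i)\to(Y,0)$ with $\kappa_i\to0$. By (A4) there are $(n,\eps_i)$-splittings $u_i$ of $B_4(y_i)$, with $\eps_i\to0$, which converge uniformly to the identity. By the weak type maximal inequality, there is $z_i\in B_1(y_i)$ such that
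\[
\fint_{B_s(z_i)}\|G_{u_i}-\Id\|\le C\eps_i\qquad\text{for all }s\le2 .
\]
In particular $du_i(z_i)$ is invertible for large $i$.

We claim that, for large $i$, the point $z_i$ is the only preimage of $u_i(z_i)$. If $z_i'$ is another one, then $s_i=\dist(z_i,z_i')\to0$. Rescale by $s_i$. By (A3), the maps $(u_i-u_i(z_i))/s_i$ subconverge to a harmonic map into $\R^n$, defined on a whole blow-up space, with Gram matrix $\Id$. This map identifies two points at distance $1$, which contradicts (R1).

Since $Y$ is convex, a partition of unity provides continuous maps $\Phi_i:B_{30}(y_i)\to Y\subset\R^n$ which converge uniformly to the identity and agree with $u_i$ on $B_3(y_i)$. For large $i$, the map $\Phi_i:\Phi_i^{-1}(\bB^n_{20})\to\bB^n_{20}$ is proper, and $u_i(z_i)$ has exactly one preimage, which is non-degenerate. Its degree modulo $2$ is therefore $1$, and it is onto. Hence $\bB^n_{20}\subset Y$, so $Y=\R^n$. Moreover, for any $s\in(1,2)$ and large $i$ we have $\bB^n_1\subset u_i(B_s(y_i))$, so
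\[
\omega_n\le\int_{B_s(y_i)}\sqrt{\det G_{u_i}}\di\nu_{g_i}\le(1+\eps_i)^{n/2}e^{\kappa_i}\meas_i(B_s(y_i))\longrightarrow c\,\omega_ns^n .
\]
Letting $s\to1$ gives $c\ge1$.
\end{proof}

\begin{prop}\label{prop:reif}
For all $v,\eps>0$ there is $\eta=\eta(n,v,\eps)>0$ with the following property. Let $x$ be a point of an $\eta$-admissible space with $V(x,1)\ge v$. If $B_s(x)$ is $(n-1,\eta)$-symmetric for some $s\le1$, then
\[
\dGH(B_t(y),\bB^n_t)\le\eps t\qquad\text{for all }y\in B_{\eta s}(x)\text{ and }t\le\eta s .
\]
\end{prop}

\begin{proof}
Take counterexamples $x_i,s_i,y_i,t_i$ with $\eta_i\to0$. After rescaling by $s_i$, a subsequence converges to a blow-up space $(Y,x)$, and $y_i\to x$. The unit ball at $x$ is isometric to the unit ball of a cone $\R^{n-1}\times C(Z)$. This cone is the tangent cone of $Y$ at $x$, so it is $(\R^n,\cH^n)$ by (R3) and Proposition \ref{prop:vol}. Hence $V(x,\tau)\to1$ as $\tau\to0$.

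Since $t_i/s_i\to0$, Proposition \ref{prop:BG} gives, for all $A>0$ and $\tau\in(0,1)$,
\[
\liminf_iV(y_i,At_i)\ge\lim_iV(y_i,\tau s_i)=V(x,\tau).
\]
So any limit $(Y',y)$ of the spaces rescaled by $t_i$ and based at $y_i$ has $V(y,\cdot)\equiv1$. It is $\R^n$ by (R3), a contradiction.
\end{proof}

\section{Almost splitting maps along necks}\label{sec:necks}

In this section and the next one we fix $v,\eta>0$ and $k\in\{0,\dots,n\}$. All constants may depend on $n$, $v$ and $\eta$. In an admissible space we set, for $r\in(0,1]$,
\[
S_r:=\{x:\ V(x,1)\ge v\text{ and }B_s(x)\text{ is $(k+1,\eta)$-symmetric for no }s\in[r,1]\},
\]
and $S_0:=\bigcap_{r>0}S_r$. These sets are closed and increase with $r$.

\subsection{Necks}

\begin{D}
Let $M$ be a $\kappa$-admissible manifold, $\eps\in(0,1)$ and $\delta\in(0,1/32]$. A triple $(x,r,F)$ with $F\subset B_{2r}(x)\subset M$ is an \emph{$(\eps,\delta)$-neck} if
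\begin{enumerate}[(N1)]
\item $\kappa\le\delta$, $r\le\delta$ and $x\in S_{\delta r}$;
\item $\Theta(y,r)-\Theta(y,r/\delta)\le\delta$ for all $y\in F$;
\item for every $s\in[\delta r,r]$, at least $\eps(r/s)^k$ balls of radius $s$ are needed to cover $F$.
\end{enumerate}
Its \emph{defect} is $\cE(x,r,F):=\sup_{y\in F}e(y,16r)$.
\end{D}

This is a one-scale analogue of the neck regions of \cite{CJN}. An $(\eps,\delta)$-neck is also an $(\eps,\delta')$-neck for $\delta'\ge\delta$. By Proposition \ref{prop:sum}, its defect is at most $C\delta$.

\begin{lemma}\label{lem:limit}
Let $(x_i,r_i,F_i)$ be $(\eps,\delta_i)$-necks with $\delta_i\to0$. After rescaling by $r_i$, a subsequence of $(M_i,x_i)$ converges to a cone $Y=\R^k\times C(Z)$, with measure $\cH^n$, where $C(Z)$ contains no line. Call $\R^k\times\{\text{vertex}\}$ the spine of $Y$. The sets $F_i$ subconverge to a subset of the spine which contains $k+1$ affinely independent points. Every limit of points $z_i\in S_{\delta_ir_i}$, in particular the limit of $x_i$, lies on the spine.
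\end{lemma}

\begin{proof}
A subsequence converges to a blow-up space $Y$, and $F_i$ converges to a non-empty compact set $F$. By (N2), \eqref{eq:Theta}, Proposition \ref{prop:vol} and (R3), the space $Y$ is a cone with vertex $y$ for every $y\in F$. Fix such a $y$. By (R1) we can write $Y=\R^l\times C(Z)$, where $C(Z)$ contains no line and $y$ lies on the spine $\R^l\times\{\text{vertex}\}$.

Let $y'\ne y$ be another point of $F$. As $y'$ is a vertex, the segment from $y'$ to $y$ extends beyond $y$ as a minimizing geodesic. Dilating about $y$, we see that $y$ and $y'$ lie on a line. Hence $F$ is contained in the spine. If $k\ge1$ and $F$ were contained in an affine subspace of dimension $k-1$, then for any $s<1$ and large $i$ we could cover $F_i$ by $Cs^{1-k}$ balls of radius $s$. For small $s$ this contradicts (N3). So $F$ contains $k+1$ independent points, and $l\ge k$.

Let $z$ be a limit of points $z_i\in S_{\delta_ir_i}$. No ball centred at $z$ is $(k+1,\eta)$-symmetric. The tangent cones at $z$ are metric cones, so none of them splits off $\R^{k+1}$. Taking $z_i=x_i$ gives $l=k$. Finally, a point of $C(Z)$ other than the vertex is interior to a ray, so its tangent cones contain a line. By (R1), $z$ must lie on the spine.
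\end{proof}

\begin{lemma}\label{lem:neck}
For all $\eps,\beta>0$ there is $\delta>0$ such that every $(\eps,\delta)$-neck $(x,r,F)$ has the following properties.
\begin{enumerate}[\rm(a)]
\item $|\Theta(x,r)-\Theta(y,r)|\le\beta$ for all $y\in F$.
\item The ball $B_{4r}(x)$ admits a $(k,\beta)$-splitting.
\item If $u$ is a $(k,\delta)$-splitting of $B_r(x)$ and $z\in S_{\delta r}$ satisfies $r/4\le\dist(x,z)\le r/2$, then $|u(x)-u(z)|\ge\dist(x,z)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by contradiction and apply Lemma \ref{lem:limit}. Assertion (a) follows from \eqref{eq:Theta}, because $V(\cdot,1)$ is constant on the spine. Assertion (b) follows from (A4) applied to the projection onto $\R^k$.

For (c), the maps $(u_i-u_i(x_i))/r_i$ subconverge to a harmonic map $u$ on $B_1(x)\subset Y$ with $G_u=\Id$. For a unit vector $\xi$, apply (R4) to $w=\langle\xi,u\rangle$. Letting $s\to0$ gives $|d\ell|=1$, and then $w'=0$. So $u$ is the projection onto $\R^k$ followed by an isometry. The limit points $x$ and $z$ lie on the spine, hence $|u(x)-u(z)|=\dist(x,z)\ge1/4$. This is a contradiction.
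\end{proof}

\subsection{Sharp cone splitting}

The point of the next lemma is that the bound is linear in $e$.

\begin{lemma}\label{lem:b}
Let $y$ be a point of a $\kappa$-admissible manifold $M$ with $V(y,1)\ge v'>0$. Let $r\le1/32$ be such that $B_{32r}(y)\ne M$ and $e(y,16r)\le1$, and set $\rho=\dist(y,\cdot)$. Then there is a smooth function $b$ on $B_{8r}(y)$ with $Lb=2n$, $|db|\le Cr$ and
\[
\fint_{B_{4r}(y)}\Big(\frac{|b-\rho^2|}{r^2}+|\Hess b-2g|^2+(\Ric+\Hess\psi+\kappa g)(\nabla b,\nabla b)\Big)\le Ce(y,16r),
\]
where $C=C(n,v')$.
\end{lemma}

\begin{proof}
Rescale by $r$, and write $\kappa'=\kappa r^2$, $B=B_{16}(y)$ and $e=e(y,16)$. The balls that appear below have measure comparable to $1$. Since $B_{32}(y)\ne M$, the Sobolev inequality holds on $H^{1,2}_0(B)$ without zero order term. Let $b$ solve $Lb=2n$ with $z:=b-\rho^2\in H^{1,2}_0(B)$. Then $Lz=\sigma_y$.

Let $\phi\in H^{1,2}_0(B)$ be defined by
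\[
\int_B\langle d\phi,d\zeta\rangle=\int_B\Big(\zeta\operatorname{sgn}z+\Big\langle d\zeta,\frac{dz}{|dz|}\Big\rangle\Big)\qquad\text{for all }\zeta\in H^{1,2}_0(B),
\]
where $dz/|dz|:=0$ on $\{dz=0\}$. The data are bounded by $1$, so Stampacchia's maximum principle, which only uses the Sobolev inequality, gives $\|\phi\|_\infty\le C$. Take $\zeta=z$, and approximate $\phi$ in $H^{1,2}_0(B)$ by compactly supported Lipschitz functions obeying the same bound. We get
\begin{equation}\label{eq:L1}
\int_B(|z|+|dz|)=\int_B\langle d\phi,dz\rangle\le C|\sigma_y|(B)\le Ce .
\end{equation}
In particular $\int_B|b|\le C$, so $|db|\le C$ on $B_8(y)$ by (A1). Since $|d\rho^2|^2=4\rho^2$ almost everywhere,
\begin{equation}\label{eq:eik}
\big||db|^2-4b\big|\le C(|dz|+|z|)\qquad\text{a.e.\ on }B_8(y).
\end{equation}

Bochner's formula and the identity $\Delta b=2n+\langle d\psi,db\rangle$ give
\begin{multline*}
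|\Hess b-2g|^2+(\Ric+\Hess\psi+\kappa'g)(\nabla b,\nabla b)\\
=\tfrac12L(|db|^2-4b)-4\langle d\psi,db\rangle+\kappa'|db|^2 .
\end{multline*}
Integrate against the cut-off function $\chi$ of $B_8(y)$ given by (A2). The first term on the right contributes at most $Ce$, by \eqref{eq:L1} and \eqref{eq:eik}. The third contributes at most $C\kappa'\le Ce$. For the second,
\[
-\int\chi\langle d\psi,db\rangle=\int\big(\psi-\inf_B\psi\big)\big(2n\chi+\langle d\chi,db\rangle\big)\le Ce .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:decay}
For every $\eps>0$ there are $\delta>0$ and an integer $\Lambda\ge1$ with the following property. If $(x,r,F)$ is an $(\eps,\delta)$-neck and $w$ is harmonic on $B_r(x)$ with $|dw|\le2$, then for some $p\in\{1,\dots,\Lambda\}$,
\[
D(w,x,2^{-p}r)\le\tfrac12D(w,x,r)+\Lambda\,\cE(x,r,F).
\]
\end{prop}

\begin{proof}
Suppose not. Then there are $(\eps,\delta_i)$-necks $(x_i,r_i,F_i)$ with $\delta_i\to0$ and defects $\cE_i\to0$, and harmonic functions $w_i$ with $|dw_i|\le2$, such that after rescaling by $r_i$,
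\begin{equation}\label{eq:contra}
D(w_i,x_i,2^{-p})>\tfrac12D_i+i\,\cE_i\quad\text{for }1\le p\le i,\qquad D_i:=D(w_i,x_i,1).
\end{equation}
The case $p=1$ and doubling show that $D_i>0$ and $\cE_i/D_i\to0$. Let $(Y,x)$ be the limit given by Lemma \ref{lem:limit}.

\textbf{Step 1.} We subtract the affine part of $w_i$. Choose $y_i^0,\dots,y_i^k\in F_i$ converging to affinely independent points $y^0,\dots,y^k$ of the spine. Since $Y$ is unbounded, Lemma \ref{lem:b} applies at $y_i^a$ for large $i$. It gives functions $b_i^a$ which converge uniformly on $B_2(x_i)$ to $\dist^2(y^a,\cdot)$. The differences $\ell_i^a:=b_i^a-b_i^0$ are harmonic and uniformly Lipschitz. As $\Hess\ell^a_i=(\Hess b^a_i-2g)-(\Hess b^0_i-2g)$, they satisfy
\[
D(\ell_i^a,x_i,1)\le C\cE_i=o(D_i).
\]
The functions $1,\ell_i^1,\dots,\ell_i^k$ converge uniformly to a basis of the affine functions of the $\R^k$ variable.

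Let $\tilde w_i$ be $w_i$ minus its orthogonal projection in $L^2(B_{1/2}(x_i))$ onto their span. Since $|dw_i|\le2$, the coefficients of the $\ell_i^a$ in this projection are bounded. Because $D^{1/2}$ is a seminorm, \eqref{eq:contra} implies
\begin{equation}\label{eq:contra2}
\frac{D(\tilde w_i,x_i,1)}{D_i}\to1,\qquad\liminf_i\frac{D(\tilde w_i,x_i,2^{-p})}{D(\tilde w_i,x_i,1)}\ge\frac12\quad\text{for every }p\ge1 .
\end{equation}

\textbf{Step 2.} Let $\hat w_i$ be the multiple of $\tilde w_i$ with $\fint_{B_1(x_i)}|d\hat w_i|^2=1$. By \eqref{eq:Cacc} and \eqref{eq:contra2} with $p=1$, the sequence $D(\hat w_i,x_i,1)$ is bounded. Along a subsequence it converges to some $\lambda\ge0$, and $\hat w_i$ converges, as in (A3), to a harmonic function $\hat w$ on $B_1(x)$. This function is orthogonal on $B_{1/2}(x)$ to the affine functions, so (R4) gives
\begin{equation}\label{eq:tozero}
\lim_{s\to0}\fint_{B_s(x)}|d\hat w|^2=0 .
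\end{equation}
By \eqref{eq:contra2} and \eqref{eq:Cacc}, we have $\lambda\le C\fint_{B_{2^{1-p}}(x)}|d\hat w|^2$ for every $p\ge2$. Hence $\lambda=0$.

Now $\big|d|d\hat w_i|\big|^2\le Q(\hat w_i)$. The Poincar\'e inequality and the normalization then give $\fint_{B_1(x_i)}(|d\hat w_i|-1)^2\to0$. Thus $\fint_{B_s(x)}|d\hat w|^2=1$ for all $s<1$, which contradicts \eqref{eq:tozero}.
\end{proof}

\subsection{Non-degeneration}

\begin{prop}\label{prop:nondeg}
For all $\eps,\beta>0$ there is $\delta>0$ with the following property. Let $r_j=2^{-j}R$, and let $(x,r_j,F_j)$, $0\le j\le J$, be $(\eps,\delta)$-necks such that
\[
\sum_{j=0}^J\cE(x,r_j,F_j)\le\delta .
\]
Then any $(k,\delta)$-splitting $u$ of $B_{2R}(x)$ is a $(k,\beta)$-splitting of $B_{r_j}(x)$ for all $j\le J$.
\end{prop}

\begin{proof}
All balls are centred at $x$. Constants may depend on $\eps$ but not on $J$. The case $j=0$ follows from doubling, so it suffices to treat $j=J\ge1$. Fix a unit vector $\xi\in\R^k$ and set
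\[
w=\langle\xi,u\rangle,\qquad z=1+\delta-|dw|^2,\qquad D_j=D(w,x,r_j).
\]
Then $z\ge0$ and $\fint_{B_{2R}}z\le2\delta$. By \eqref{eq:Cacc}, $D_0\le C\delta$.

Applying Proposition \ref{prop:decay} repeatedly, we find indices $0=j_0<\dots<j_q\le J$, with $j_{l+1}-j_l\le\Lambda$ and $J-j_q<\Lambda$, such that
\[
D_{j_{l+1}}\le\tfrac12D_{j_l}+\Lambda\,\cE(x,r_{j_l},F_{j_l}).
\]
Summing gives $\sum_lD_{j_l}\le2D_0+2\Lambda\delta$. Since $D_{j+1}\le CD_j$, we conclude that
\begin{equation}\label{eq:sumD}
\sum_{j=0}^JD_j\le C\delta .
\end{equation}

Let $\chi$ be the cut-off function of $B_R$. By \eqref{eq:Boch} we have $-Lz\le2Q(w)$, and also $|dz|\le4Q(w)^{1/2}$. Hence
\[
-L(\chi z)\le2Q(w)\un_{B_R}+C\big(R^{-1}Q(w)^{1/2}+R^{-2}z\big)\un_{B_R\setminus B_{R/2}} .
\]
For $y\in B_R$, the Gaussian upper bound gives
\[
\Gamma(y):=\int_{r_J^2}^{R^2}H(t,x,y)\di t\le C\sum_{j=0}^Jr_j^{2-n}e^{-\dist^2(x,y)/5r_j^2}\le C\sum_{j=0}^Jr_j^{2-n}\un_{B_{r_j}}(y).
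\]
Indeed, the terms with $r_j\le\dist(x,y)$, if any, add up to at most $C\dist(x,y)^{2-n}$, which is comparable to the last term with $r_j>\dist(x,y)$. Using the Gaussian lower bound and \eqref{eq:sumD}, we obtain
\begin{align*}
C^{-1}\fint_{B_{r_J}}z\le P_{r_J^2}(\chi z)(x)&=P_{R^2}(\chi z)(x)-\int\Gamma\,L(\chi z)\\
&\le C\Big(\delta+\sum_{j=0}^JD_j+D_0^{1/2}\Big)\le C\sqrt\delta .
\end{align*}
By polarization, $\fint_{B_{r_J}}\|G_u-\Id\|\le C\sqrt\delta$. This is at most $\beta$ when $\delta$ is small.
\end{proof}

\section{Size and rectifiability of the strata}\label{sec:strata}

The goal of this section is the following result.

\begin{theorem}\label{th:adm}
There are $\kappa_0,C_0>0$, depending only on $n,v,\eta$, such that the following hold in every $\kappa_0$-admissible space.
\begin{enumerate}[\rm(A)]
\item For $0<r\le R_0\le1$ and any point $z$, the set $S_r\cap B_{R_0}(z)$ can be covered by at most $C_0(R_0/r)^k$ balls of radius $r$. Moreover, $\cH^k(S_0\cap B_{R_0}(z))\le C_0R_0^k$.
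\item The set $S_0$ is $k$-rectifiable.
\end{enumerate}
\end{theorem}

\subsection{A stopping time argument}

Both parts rest on the next proposition.

\begin{prop}\label{prop:key}
Let $a\in(0,1)$ and $\eps=8^{-k}a/4$. There is $\delta\in(0,1/32]$ with the following property. Let $M$ be a $\delta$-admissible manifold, $R\le\delta$, $r_j=2^{-j}R$ and $J\ge0$. Let $\mu$ be a measure carried by a finite set $P\subset S_{\delta r_J}$ with $\diam P\le R/2$. Assume that
\begin{enumerate}[\rm(i)]
\item $\mu(P)\ge aR^k$, and $\mu(B_s(z))\le s^k$ for all $z\in M$ and $s\ge\delta r_J$;
\item if $y\in P$, $0\le j\le J$ and $\mu(B_{2r_j}(y))\ge\eps r_j^k$, then $\Theta(y,r_j)-\Theta(y,R/\delta)\le\delta$.
\end{enumerate}
Then there are a set $G\subset P$ with $\mu(G)\ge\mu(P)/2$ and a $2$-Lipschitz map $u:G\to\R^k$ such that, for all $x,y\in G$,
\[
\mu(B_{r_J}(x))\ge\eps r_J^k,\qquad\text{and}\qquad|u(x)-u(y)|\ge\tfrac12\dist(x,y)\ \text{ if }\ \dist(x,y)\ge r_J .
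\]
\end{prop}

\begin{proof}
For $x\in P$, let $j(x)$ be the largest $j\le J$ such that $\mu(B_{r_l}(x))\ge\eps r_l^k$ for all $l\le j$. It is well defined because $P\subset B_R(x)$.

\textbf{Step 1.} We construct necks. For $y\in P$, set $e_j(y)=e(y,16r_j)$ if $\mu(B_{2r_j}(y))\ge\eps r_j^k$, and $e_j(y)=0$ otherwise. By (ii) and Proposition \ref{prop:sum}, applied down to the last index for which this inequality holds,
\[
\sum_{j=0}^Je_j(y)\le C\delta .
\]
For $x\in P$ and $j\le J$, set
\[
\cE_j(x)=\frac2{\eps r_j^k}\int_{B_{r_j}(x)}e_j\di\mu,\qquad F_j(x)=\{y\in P\cap B_{r_j}(x):\ e_j(y)\le\cE_j(x)\}.
\]
Let $j\le j(x)$. Every $y\in P\cap B_{r_j}(x)$ has $\mu(B_{2r_j}(y))\ge\eps r_j^k$. So $e_j(y)=e(y,16r_j)$, and (N2) holds at $y$ by (ii). By Markov's inequality $\mu(F_j(x))\ge\eps r_j^k/2$, and then (i) gives (N3) with $\eps/2$. Thus $(x,r_j,F_j(x))$ is an $(\eps/2,\delta)$-neck with defect at most $\cE_j(x)$.

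By Fubini's theorem and (i),
\[
\int\sum_{j=0}^J\cE_j\di\mu\le\frac2\eps\int\sum_{j=0}^Je_j\di\mu\le\frac{C\delta}\eps\,\mu(P).
\]
So, if $\delta$ is small, the set $P'=\{x\in P:\sum_j\cE_j(x)\le\sqrt\delta\}$ has $\mu(P')\ge\frac34\mu(P)$.

\textbf{Step 2.} We construct $u$. All the results of Section \ref{sec:necks} are used with $\eps/2$. Let $\delta_1$ be given by Lemma \ref{lem:neck}(c), and let $\delta_2\le\delta_1$ be given by Proposition \ref{prop:nondeg} with $\beta=\delta_1$. Fix $x_0\in P$. If $\delta\le\delta_2^2$ is small enough, Lemma \ref{lem:neck}(b) and doubling provide a map $u:B_{4R}(x_0)\to\R^k$ which is a $(k,\delta_2)$-splitting of $B_{2R}(x)$ for every $x\in P$. It is $2$-Lipschitz on $P$.

For $x\in P'$ and $j\le j(x)$, Proposition \ref{prop:nondeg} shows that $u$ is a $(k,\delta_1)$-splitting of $B_{r_j}(x)$. If $y\in P$ and $\dist(x,y)\ge r_{j(x)}/4$, there is $j\le j(x)$ with $r_j/4\le\dist(x,y)\le r_j/2$. Lemma \ref{lem:neck}(c) therefore gives
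\begin{equation}\label{eq:sep}
|u(x)-u(y)|\ge\tfrac12\dist(x,y)\qquad\text{for }x\in P',\ y\in P,\ \dist(x,y)\ge r_{j(x)}/4 .
\end{equation}

\textbf{Step 3.} We estimate the measure of $P''=\{x\in P':j(x)<J\}$. For $x\in P''$ set $s_x=r_{j(x)}/2$, so that $\mu(B_{s_x}(x))<\eps s_x^k$. Choose points $x_1,x_2,\dots$ of $P''$ successively, each one with the largest $s_x$ among the points not covered by the balls $B_{s_{x_l}}(x_l)$ already chosen. These balls cover $P''$, and $\dist(x_l,x_{l'})\ge\max(s_{x_l},s_{x_{l'}})$ for $l\ne l'$.

By \eqref{eq:sep}, the Euclidean balls with centres $u(x_l)$ and radii $s_{x_l}/4$ are disjoint. They all lie in a ball of radius $2R$, so $\sum_ls_{x_l}^k\le8^kR^k$. (For $k=0$, \eqref{eq:sep} says that there is at most one $x_l$.) Hence
\[
\mu(P'')\le8^k\eps R^k\le\tfrac14\mu(P).
\]
The set $G=P'\setminus P''$ has the required properties.
\end{proof}

\subsection{The covering estimate}

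\begin{proof}[Proof of {\rm(A)} in Theorem \ref{th:adm}]
The bound on $\cH^k$ follows from the covering bound by letting $r\to0$ and enlarging $C_0$. For fixed $r$, points converging to a point of $S_r$ eventually belong to the set $S_r$ defined with $\eta/2$ and $v/2$. By doubling, it is therefore enough to work on a manifold, and to show that an $r$-separated set $P_0\subset S_r\cap B_{R_0}(z)$ has at most $C(R_0/r)^k$ points.

Let $\eps$ and $\delta$ be given by Proposition \ref{prop:key} for $a=4^{-k}/2$. Choose $\theta\le\delta/2$ such that Lemma \ref{lem:neck}(a) holds for $(\eps/2,\theta)$-necks with $\beta=\delta/2$, and assume that $\kappa_0\le\theta$. If $r>\theta$, the bound follows from doubling. So let $r\le\theta$. For $E\ge0$, set
\[
N(E):=\sup\Big\{\#A\cdot\Big(\frac rs\Big)^k:\ s\in[r,\theta],\ A\subset P_0,\ \diam A\le\frac s2,\ \Theta\Big(\cdot,\frac s\theta\Big)\ge E\text{ on }A\Big\}.
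\]
This number is finite. We claim that, for some $K=K(n,v,\eta)$,
\begin{equation}\label{eq:ind}
N(E)\le K\big(N(E+\theta)+1\big).
\end{equation}
By \eqref{eq:Theta}, $N(E)=0$ for $E>C(n)$. So \eqref{eq:ind} implies $N(0)\le C$. Splitting $P_0$ into a bounded number of sets of diameter at most $\frac12\min(R_0,\theta)$ then gives the result.

Suppose that $N:=N(E)>K(N(E+\theta)+1)$, with $K$ large. Choose an admissible pair $(A,s)=(P,R)$ in the definition of $N$ such that $\#P\cdot(r/R)^k\ge N/2$. Let $\mu$ be the measure which gives mass $r^k/(4^kN)$ to each point of $P$. Then $\mu(P)\ge aR^k$. For $s\ge r$ and $z'\in M$, the pair $(P\cap B_s(z'),\min(4s,R))$ is admissible too, because $\Theta$ is monotone. Hence
\begin{equation}\label{eq:upper}
\mu(B_s(z'))\le s^k\qquad\text{for all }s\ge r .
\end{equation}
The set $P$ is $r$-separated and $\#P\ge K/2$. By doubling, $R\ge r/\theta$ if $K$ is large. Set $r_j=2^{-j}R$ and choose $J$ with $r/\theta\le r_J<2r/\theta$. Then $P\subset S_{\delta r_J}$, and assumption (i) of Proposition \ref{prop:key} holds.

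Let us check (ii). Let $y\in P$ and $j\le J$ be such that $\mu(B_{2r_j}(y))\ge\eps r_j^k$, and set
\[
F=\{y'\in P\cap B_{2r_j}(y):\ \Theta(y',r_j)<E+\theta\}.
\]
The other points of $P\cap B_{2r_j}(y)$ can be split into $C(\theta)$ sets of diameter at most $\theta r_j/2$. Each of these sets, with $s=\theta r_j\in[r,\theta]$, is admissible in the definition of $N(E+\theta)$. Their total measure is thus at most
\[
C(\theta)\,r_j^k\,\frac{N(E+\theta)}N\le\frac{C(\theta)}K\,r_j^k\le\frac\eps2r_j^k
\]
for large $K$. So $\mu(F)\ge\eps r_j^k/2$. Together with \eqref{eq:upper} and the bound $\Theta(\cdot,r_j/\theta)\ge E$ on $P$, this shows that $(y,r_j,F)$ is an $(\eps/2,\theta)$-neck. By Lemma \ref{lem:neck}(a),
\[
\Theta(y,r_j)\le E+\theta+\delta/2\le\Theta(y,R/\theta)+\delta\le\Theta(y,R/\delta)+\delta ,
\]
which is (ii).

Proposition \ref{prop:key} now gives a point $x$ with $\mu(B_{r_J}(x))\ge\eps r_J^k\ge\eps r^k$. But $B_{r_J}(x)$ contains at most $C(\theta)$ points of $P$, so $\mu(B_{r_J}(x))\le C(\theta)r^k/K$. For large $K$ this is a contradiction, and \eqref{eq:ind} is proved.
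\end{proof}

\subsection{Rectifiability}

\begin{proof}[Proof of {\rm(B)} in Theorem \ref{th:adm}]
By (A), the measure $\cH^k$ is locally finite on $S_0$. This settles the case $k=0$, so let $k\ge1$. By exhaustion, it suffices to show that every compact set $A\subset S_0$ with $\cH^k(A)>0$ contains a compact set of positive measure which is bi-Lipschitz equivalent to a subset of $\R^k$.

In a metric space, a compact set of finite $\cH^k$ measure has upper $k$-density at least $2^{-k}$ at almost all of its points \cite[2.10.19]{Federer}. So there is $c_k\in(0,1)$ such that every compact $A'\subset S_0$ of positive measure contains, for arbitrarily small $R$, a compact set $A''$ with
\[
\diam A''\le R/4,\qquad\cH^k(A'')\ge c_kR^k .
\]
We may assume that $C_0\ge1$. Let $\delta$ be given by Proposition \ref{prop:key} for $a=c_k/(4^kC_0)$ and the parameters $\eta/2$, $v/2$. We require that $\kappa_0\le\delta$.

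The functions $\Theta(y,\cdot)$ are monotone and bounded. Hence there are $R_1\in(0,1]$ and a compact set $A'\subset A$ of positive measure such that
\[
\Theta(y,s)-\Theta(y,R_1)\le\delta/2\qquad\text{for all }y\in A'\text{ and }s\le R_1 .
\]
Choose $R\le\delta R_1$ and $A''\subset A'$ as above, and let $\mu$ be the restriction of $(4^kC_0)^{-1}\cH^k$ to $A''$.

Fix $J$ and set $r_J=2^{-J}R$. Push $\mu$ forward to a finite $(\delta r_J/4)$-net of $A''$ by a nearest point map. Then move this net to an approximating manifold $M_i$. For large $i$, distances in the net change by at most $\delta r_J/4$, and $\Theta(\cdot,s)$ changes by at most $\delta/4$ for $s\in[r_J,1]$. Moreover, the new points lie in the set $S_{\delta r_J}$ defined with $\eta/2$ and $v/2$. The mass of a ball of radius $s\ge\delta r_J$ in $M_i$ comes from a subset of $A''$ of diameter at most $3s$, so it is at most $s^k$ by (A). Thus Proposition \ref{prop:key} applies.

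Going back to the net, we obtain a finite set $G_J\subset A''$ and a map $u_J:G_J\to\R^k$ such that $\mu(B_{r_J}(G_J))\ge\mu(A'')/2$ and
\[
\tfrac12\dist(x,y)-r_J\le|u_J(x)-u_J(y)|\le2\dist(x,y)+r_J\qquad\text{for }x,y\in G_J .
\]
After translations, the maps $u_J$ are uniformly bounded. As $J\to\infty$, their graphs subconverge in the Hausdorff sense to the graph of a $2$-bi-Lipschitz map defined on a compact set $G\subset A''$. Every neighbourhood of $G$ has $\mu$-measure at least $\mu(A'')/2$, so $\mu(G)>0$.
\end{proof}

\section{Regularity of non-collapsed Kato limits}

Let $(X,\dist,o)$ be the limit of manifolds $(M_i,g_i,o_i)$ satisfying \eqref{K} and \eqref{NC}. Let $\nu$ be any subsequential limit of the measures $\nu_{g_i}$, and fix a ball $B\subset X$. By Theorem \ref{th:BG}, \eqref{NC} and a chain of balls, there is $v_B>0$ such that
\begin{equation}\label{eq:Ahl}
v_Br^n\le\nu(B_r(x))\le C(n)r^n\qquad\text{for }x\in B,\ r\le\sqrt T .
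\end{equation}
For $B=B_{\sqrt T}(o)$, the constant $v_B$ depends only on $n$ and $v$.

Given $\kappa\in(0,1]$, Proposition \ref{prop:TC} turns the metrics $\tau^{-2}g_i$ into $\kappa$-admissible manifolds as soon as $\tau\le\tau(n,f,\kappa)$. Passing to a subsequence, we obtain a distance $\dist_\tau$ and a measure $\meas_\tau$ on $X$ such that $X_\tau:=(X,\dist_\tau,\meas_\tau)$ is a $\kappa$-admissible space and
\begin{equation}\label{eq:comp}
\tau^{-1}\dist\le\dist_\tau\le e^\kappa\tau^{-1}\dist,\qquad\tau^{-n}\nu\le\meas_\tau\le e^{2\kappa}\tau^{-n}\nu .
\end{equation}
In $X_\tau$ we have $V(x,1)\ge v':=c(n)v_B$ for $x\in B$. Note that $v'$ depends neither on $\kappa$ nor on $\tau$. Moreover, concentric balls of radius $s$ for $\dist_\tau$ and for $\tau^{-1}\dist$ are at Gromov--Hausdorff distance at most $C\kappa s$.

\begin{proof}[Proof of Theorem \ref{th:strata}]
We begin with (ii). By Theorem \ref{th:BG}, the volume ratio of $(X,\dist,\nu)$ satisfies
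\[
V(x,R)\le e^{Cf(R^2)}\liminf_{r\to0}V(x,r).
\]
Letting $R\to0$, we see that $\vartheta(x):=\lim_{r\to0}V(x,r)$ exists. By \eqref{eq:comp}, every limit $(Y,y)$ of rescalings of $(X,\dist,\nu,x)$ by factors tending to $0$ is a blow-up space, and it satisfies $V(y,\cdot)\equiv\vartheta(x)$. By Proposition \ref{prop:vol} and (R3), $Y$ is a metric cone, and it is $\R^n$ if and only if $\vartheta(x)=1$. For the same reasons, it is $\R^n$ as soon as it splits off $\R^{n-1}$. This proves (ii) and shows that $\cR=\{\vartheta=1\}$.

We turn to (iii). Given $\eta$, choose $\kappa\le\kappa_0(n,v',\eta/2)$ much smaller than $\eta$, and let $\tau\le\tau(n,f,\kappa)$. Suppose that $x\in B$ and that $B_s(x)$ is $(k+1,\eta)$-symmetric for no $s\in[r,\tau]$. Then $x$ belongs to the set $S_{r/\tau}$ of $X_\tau$, defined with $\eta/2$ and $v'$. Take $B=B_{\sqrt T}(o)$ and $\tau=\tau(n,f,\kappa)$. Theorem \ref{th:adm}(A) and \eqref{eq:Ahl} give the estimate in (iii) for $r\le\tau$, with $\nu$ in place of $\cH^n$. For $r>\tau$ it follows from \eqref{eq:Ahl} and doubling.

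If $x\in\cS^k$, then by compactness there is $\eta>0$ such that no sufficiently small ball centred at $x$ is $(k+1,\eta)$-symmetric. So $\cS^k$ is covered by the sets $S_0$ of countably many spaces $X_\tau$ as above. By Theorem \ref{th:adm}(B) and \eqref{eq:comp}, it is $k$-rectifiable.

It remains to prove (i), that is, $\nu=\cH^n$. By \eqref{eq:Ahl}, these two measures are locally comparable. Since $X\setminus\cR=\cS^{n-2}$ is $(n-2)$-rectifiable, $\vartheta=1$ almost everywhere. Since $X=\cS^n$ is $n$-rectifiable with locally finite measure, Kirchheim's theorem \cite{Kir} gives $\cH^n(B_r(x))/(\omega_nr^n)\to1$ at almost every $x$. By the Lebesgue differentiation theorem, $\di\nu/\di\cH^n=1$. As $\nu$ was an arbitrary subsequential limit, (i) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\eps=\eps(n,\alpha)$ be given by (R5), and let $\eta=\eta(n,v',\eps)$ be given by Proposition \ref{prop:reif}. Choose $\kappa\le\kappa_0(n,v',\eta)$ much smaller than $\eta$, and set $\tau=\tau(n,f,\kappa)$. Consider the set $S_0$ of $X_\tau$, defined with $k=n-2$, $\eta$ and $v'$.

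If $x\in B\setminus S_0$, then Proposition \ref{prop:reif} and (R5) provide an $\alpha$-bi-H\"older chart around $x$ for $\dist_\tau$, hence also for $\dist$. Thus
\[
B\setminus\cU_\alpha\subset S_0 .
\]
If $x\in B\cap\cR$, then for small $s$ the $\dist_\tau$-ball of radius $s$ at $x$ is $C\kappa s$-close to $\bB^n_s$, so $x\notin S_0$. Since $B$ is arbitrary, $\cR\subset\cU_\alpha$.

By Theorem \ref{th:adm} and \eqref{eq:comp}, the set $B\setminus\cU_\alpha$ is $(n-2)$-rectifiable and has finite $\cH^{n-2}$ measure. For $B=B_{\sqrt T}(o)$, the same theorem and doubling show that, for every $r\le\sqrt T$, it is covered by at most $C(n,f,v,\alpha)(\sqrt T/r)^{n-2}$ balls of radius $r$. Together with \eqref{eq:Ahl} and $\nu=\cH^n$, this gives the two estimates.
\end{proof}

\appendix
\section*{Appendix: a small Kato constant does not imply volume continuity}

We show that, for $n\ge4$, the assumption $\lim_{t\to0}f(t)=0$ cannot be dropped from Theorem \ref{th:strata}(i). The idea of creating shortcuts along curves comes from the study of scalar curvature \cite{LNN,LT}.

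Let $(\R^n/\mathbb Z^n,g_0)$ be the flat torus, with distance $\dist_0$, and let $a\in(0,1]$. For each $i$, choose a finite union $\Gamma_i$ of disjoint closed geodesics such that any two points $x,y$ lie within $1/i$ of the ends of an arc of $\Gamma_i$ of length at most $\dist_0(x,y)+2/i$. This is possible because rational directions are dense and generic translates of closed geodesics are disjoint.

Let $\rho=\dist_0(\cdot,\Gamma_i)$, and let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\eps_i>0$, set
\[
h_i=a\,\chi\Big(\frac{\log\rho}{\log\eps_i}\Big),\qquad g_i=e^{-2h_i}g_0 .
\]
Then
\[
|\Ric_{g_i}|\le C\big(|\Hess h_i|+|dh_i|^2\big)\le\frac{Ca}{|\log\eps_i|}\,\rho^{-2}\,\un_{\{\eps_i^2\le\rho\le\eps_i\}} .
\]
The metrics $g_i$ are uniformly equivalent to $g_0$, so their heat kernels satisfy uniform Gaussian bounds \cite{SC}. In particular $\int_0^1H_i(t,x,y)\di t\le C\dist_0(x,y)^{2-n}$. A ball of sufficiently small radius, depending on $i$, meets at most one strand of $\Gamma_i$. Since $n\ge4$, for $s$ small depending on $i$ we get
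\[
\int_{\{\rho\le s\}}\dist_0(x,y)^{2-n}\di\nu_{g_0}(y)\le Cs^2+Cs^{n-1}\int_s^\infty t^{2-n}\di t+C_is^{n-1}\le C(n)s^2 .
\]
Summing over the $O(|\log\eps_i|)$ dyadic values of $s$ between $\eps_i^2$ and $\eps_i$ gives $\kato_1(\R^n/\mathbb Z^n,g_i)\le C(n)a$ when $\eps_i$ is small enough.

On the other hand, $e^{-a}\dist_0\le\dist_{g_i}\le e^{-a}\dist_0+4/i$, and $\nu_{g_i}\to\nu_{g_0}$ if $\eps_i\to0$ fast enough. The limit is the torus with the distance $e^{-a}\dist_0$, and the limit measure is $e^{na}\cH^n$. Since $a$ is arbitrary, no smallness condition on the Kato constant at one scale implies volume continuity.

\end{document}
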